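\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\rh}{h^{\mathrm{Rok}}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\salg}{\sigma\text{-}\mathrm{alg}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
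\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{A Friedman--Ornstein theorem for actions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Markov chain over a non-abelian free group is isomorphic to a Bernoulli shift whenever it has a safe symbol and satisfies the Kesten--Stigum condition uniformly under conditioning. No uniqueness of Gibbs measures is assumed. As an application, the hard-core chain over the free group of rank two is Bernoulli at every fugacity below $9+\frac{21}{4}\sqrt3$ and at no fugacity above this number. Over a free group of any finite rank it is Bernoulli at every fugacity below $e^{5/2}$.
\end{abstract}
\maketitle

\section{Introduction}

Consider a free ergodic probability-measure-preserving action $G\acts(X,\mu)$ of a countably infinite group. A countable partition is \emph{generating} if its translates generate the Borel $\sigma$-algebra modulo null sets. The \emph{Rokhlin entropy} $\rh_G(X,\mu)$ is the infimum of the Shannon entropies of such partitions. The action is \emph{Bernoulli} if it is isomorphic to the shift on a product space $(\Lambda^G,\kappa^G)$. Seward extended Krieger's generator theorem to all groups and identified its boundary case.

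\begin{thm*}[Seward \cite{S1,S2}]
If $\bar p$ is a probability vector with $\rh_G(X,\mu)<\sH(\bar p)$, then there is a generating partition with distribution $\bar p$. If a generating partition $\alpha$ satisfies $\sH(\alpha)=\rh_G(X,\mu)<\infty$, then the translates of $\alpha$ are independent.
\end{thm*}

An optimal generator can therefore exist only for a Bernoulli action. For the integers, Ornstein theory recognizes such actions, and one of its first achievements was the following.

\begin{thm*}[Friedman--Ornstein \cite{FO}, 1970]
Every mixing finite-state Markov shift over $\mathbb Z$ is Bernoulli.
\end{thm*}

One of the aims stated in \cite{S1} is to carry the results of Ornstein theory beyond amenable groups. Sinai's factor theorem and the isomorphism of Bernoulli shifts of equal base entropy now hold for all countably infinite groups \cite{S3,S4}. Recognizing Bernoulli actions has proved harder, even for Markov chains over free groups; see the survey \cite{B20}. The Friedman--Ornstein theorem is false there as stated, since a mixing chain can have negative $f$-invariant \cite{B10c}.

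Much of the work on these chains concerns the weaker property of being a \emph{factor} of a Bernoulli shift. For the Ising chain on the $d$-regular tree, with second eigenvalue $\theta$, Sly showed that this property fails above the Kesten--Stigum threshold $(d-1)\theta^2=1$ (see \cite{L17}). Nam, Sly and Zhang \cite{NSZ} constructed a factor map within a constant multiple of the threshold, and a recent preprint \cite{OAI} reaches the threshold itself. Over a free group a factor map carries no information about entropy, because every Bernoulli shift is a factor of every non-trivial one \cite{B11}. In this paper we construct isomorphisms.

From now on $G$ is free on $a_1,\dots,a_r$ with $r\ge2$. We identify $G$ with its Cayley tree, whose edges are the pairs $\{g,ga_i\}$, and write $d$ for the distance. Let $K$ be a finite set with $|K|\ge2$, and write $\sigma=(\sigma_v)$ for a point of $K^G$. A probability measure $\nu$ on $K^G$ is \emph{Markov} if, for every $v$, the components of $G\setminus\{v\}$ are conditionally independent given $\sigma_v$. A \emph{Markov chain over $G$} is a shift-invariant Markov measure $\mu$. A symbol $0\in K$ is \emph{safe} if $\mu(\sigma_e=0,\sigma_s=a)>0$ for all $a\in K$ and all neighbors $s$ of $e$. When all transition probabilities are positive, every symbol is safe.

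For $u\ne v$, the \emph{influence} $\tau_\nu(u,v)$ is the largest total variation distance between the laws of $\sigma_v$ conditioned on two values of $\sigma_u$ of positive probability. We set $\tau_\nu(u,u)=1$. A \emph{tilt} of $\nu$ at $v$ is a probability measure proportional to $f(\sigma_v)\,\nu$ with $f\ge0$. It is a \emph{pin} if $f$ is the indicator of one symbol. A set is \emph{$L$-separated} if its points are at pairwise distance at least $L$.

\begin{defn}\label{DEF KS}
A Markov chain $\mu$ satisfies the \emph{uniform Kesten--Stigum condition} if there are $M,L<\infty$ and $0<\gamma<1$ such that
\begin{equation}\label{EQ KS}
\sum_{v:\,d(u,v)=n}\max\big(\tau_\nu(u,v),\tau_\nu(v,u)\big)^2\le M\gamma^n\qquad(u\in G,\ n\ge0)
\end{equation}
for every $\nu$ obtained from $\mu$ by finitely many pins at arbitrary sites and finitely many tilts on an $L$-separated set.
\end{defn}

\begin{thm}\label{THM MAIN}
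Let $\mu$ be a Markov chain over $G$ which has a safe symbol and satisfies the uniform Kesten--Stigum condition. Then $G\acts(K^G,\mu)$ is Bernoulli.
\end{thm}

Two features of the hypothesis matter in applications. The influences are only square-summable, so $\mu$ may be far inside the regime of multiple Gibbs measures. Moreover, the sum in \eqref{EQ KS} is taken for one measure $\nu$ at a time. We do not ask for a single square-summable function dominating the influences of all these measures.

Both features are needed for the hard-core model. Given a fugacity $\lambda>0$, let $R>0$ solve $R(1+R)^{2r-1}=\lambda$ and put $\theta=R/(1+R)$. The \emph{hard-core chain} $\mu_\lambda$ is the Markov chain on $\{0,1\}^G$ in which, along every edge, $0$ is followed by $1$ with probability $\theta$ and $1$ is always followed by $0$.

\begin{thm}\label{THM HC}
Let $\mu_\lambda$ be the hard-core chain over the free group of rank $r$.
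\begin{enumerate}
\item[\rm(i)] Suppose $r=2$ and set $\lambda_{\rm KS}=9+\frac{21}{4}\sqrt3=18.09\ldots$. If $\lambda<\lambda_{\rm KS}$ then $\mu_\lambda$ is Bernoulli. If $\lambda>\lambda_{\rm KS}$ then it is not even a factor of a Bernoulli shift.
\item[\rm(ii)] For every $r\ge2$ and every $\lambda<e^{5/2}$, the chain $\mu_\lambda$ is Bernoulli.
\end{enumerate}
\end{thm}

For comparison, uniqueness of the Gibbs measure is lost at $\lambda=27/16$ when $r=2$, and at $\lambda\sim e/(2r)$ when $r$ is large. At a fixed $\lambda$, the density of $\mu_\lambda$ is asymptotic to $\log(2r)/(2r)$. By Rahman and Vir\'ag \cite{RV}, this is asymptotically the largest density of an independent set that is an automorphism-equivariant factor of i.i.d.\ labels. Note also that pinning the neighbors of a path to $0$ makes the influence along that path decay at a rate independent of $r$. So for fixed $\lambda$ and large $r$ no square-summable dominating function exists.

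For the chains covered by Theorem \ref{THM MAIN}, the various entropies agree and the generator problem has a complete answer.

\begin{cor}\label{COR ENT}
Let $\mu$ be as in Theorem \ref{THM MAIN} and put
$$f=(1-2r)\,\sH(\sigma_e)+\sum_{i=1}^r\sH(\sigma_e,\sigma_{a_i}).$$
Then the Rokhlin entropy of $\mu$, and its sofic entropy for every sofic approximation, equal $f$. There is a generating partition with distribution $\bar p$ if and only if $\sH(\bar p)\ge f$. Two such chains over $G$ are isomorphic if and only if they have the same value of $f$.
\end{cor}

These results fall short of a full Ornstein theory for free groups. Our condition is only sufficient, the fugacity $\lambda_{\rm KS}$ itself is not decided, and we do not determine whether all direct factors of Bernoulli shifts are Bernoulli.

\subsection*{Outline}
A natural way to produce independent variables is to reveal the spins in a random order and transform each by its conditional distribution function. The obstacle is the inverse map. An error of size $\epsilon$ in a conditional probability changes a spin with probability of order $\epsilon$, while changing a density $\epsilon$ of the spins moves conditional probabilities by as much as $\sqrt\epsilon$. Errors can therefore grow from nothing.

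We instead observe each spin through a noisy channel, adapted to its current conditional law so that the output has a prescribed distribution. This is the principle of posterior matching from feedback communication \cite{H63,SF}. The conditional laws then respond smoothly to the outputs. Section \ref{SECT INF} contains two estimates on influences, and Section \ref{SECT PASS} defines the observations. In Section \ref{SECT LOCAL} we show that the conditional laws can be computed locally from the outputs. Decoding a measure from the innovations of an observation process is the idea used in \cite{NSZ}; our proof follows the two-copy argument of Yamada and Watanabe \cite{YW}.

Observations made simultaneously at infinitely many sites are only nearly independent. In Section \ref{SECT TOWER} we correct them by inserting further observations before them, infinitely often, in the spirit of the successive approximations of \cite{O70a,S3}. This gives an isomorphism which consumes a little outside randomness. In Section \ref{SECT ISO} we extract that randomness from the chain itself, using markers as in \cite{KS}. Section \ref{SECT HC} treats the hard-core model. Sums of squared influences for this model on finite trees were studied in \cite{EHSV,CYYZ} in connection with Glauber dynamics.

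\section{Preliminaries}

Until Section \ref{SECT HC}, the chain $\mu$ and the constants $M,L,\gamma$ are as in Theorem \ref{THM MAIN}. We write $\|\cdot\|$ for total variation distance, normalized to be at most $1$.

A \emph{label field} is an i.i.d.\ family $(t_v)_{v\in G}$ of exponential variables of mean $1$. We work on the product of $(K^G,\mu)$ with two infinite sequences of independent label fields, called \emph{shared} and \emph{private}. The shared fields generate a $\sigma$-algebra $\cS$. All processes $(x_v)_{v\in G}$ and all random subsets of $G$ are understood to be equivariant. By \eqref{EQ KS} and the Markov property, $\mu$ is mixing. So $a_1$ acts ergodically on every factor of our space.

Let $B(t)$ denote the Bernoulli shift over $G$ with base entropy $t\in[0,\infty]$. It is well defined up to isomorphism \cite{O70a,O70b,St}, and base entropies add under countable products. We identify invariant $\sigma$-algebras with the corresponding factor actions. We write $\cQ=\cP\times B(t)$ if $\cQ$ is generated by $\cP$ and an i.i.d.\ process of base entropy $t$ which is independent of $\cP$.

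\begin{lem}\label{LEM REL}
Let $\cP$ be an invariant $\sigma$-algebra and let $z$ be a finite-valued process whose coordinates are conditionally independent given $\cP$. Then $\cP\vee\salg(z)=\cP\times B(t)$ with $t=\sH(z_e\mid\cP)$.
\end{lem}

\begin{proof}
We use Thouvenot's relative isomorphism theorem (\cite{T75,K84}; see also \cite[\S11]{A18}). It says that if a finite-valued process of an ergodic transformation is relatively very weak Bernoulli over a factor $\cP$, then together with $\cP$ it generates the same $\sigma$-algebra as $\cP$ and some i.i.d.\ process independent of $\cP$. Conditional independence trivially implies the relative very weak Bernoulli property. So the theorem applies to $(z_g)_{g\in\langle a_1\rangle}$, whose relative entropy is $t$. Call the resulting process $(Y_g)_{g\in\langle a_1\rangle}$ and extend it to $G$ by equivariance. Given $\cP$, the restrictions of $z$ to different left cosets of $\langle a_1\rangle$ are independent. Hence so are those of $Y$.
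\end{proof}

We next describe the conditional laws which will occur. Let $U\subseteq G$ be $L$-separated. Let $\cN(U)$ be the weak closure of the set of measures obtained from $\mu$ by finitely many pins, and finitely many tilts on $U$. Let $Z$ be a finite set containing a blank symbol $*$. Define $\cN(U,Z)$ to be the set of laws of configurations $x=(\sigma,z)\in(K\times Z)^G$ such that:
\begin{itemize}
\item the law of $\sigma$ is in $\cN(U)$;
\item given $\sigma$, the $z_v$ are independent, and the law of $z_v$ depends only on $v$ and $\sigma_v$;
\item $z_v=*$ for $v\notin U$.
\end{itemize}

\begin{lem}\label{LEM CLASS}
The set $\cN(U,Z)$ is compact and closed under tilts at sites of $U$. Its members, as measures on $(K\times Z)^G$, are Markov and satisfy \eqref{EQ KS}.
\end{lem}

\begin{proof}
Tilts preserve the Markov property, which is also a closed condition. Influences are lower semicontinuous, and attaching the variables $z_v$ does not increase them. Tilting by a function of positive integral is continuous. A tilt by a function of $x_v$ tilts the law of $\sigma$ at $v$ and changes the conditional law of $z_v$ given $\sigma_v$. Compactness follows from that of $\cN(U)$ and of the set of stochastic matrices.
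\end{proof}

By an \emph{observation} of $x_u$ we mean a finite-valued variable $o_u$ whose conditional law given $x$ depends only on $x_u$. Observations at different sites are assumed conditionally independent given $x$. Conditioning on one observation is a tilt. By martingale convergence, $\cN(U,Z)$ is therefore almost surely preserved by conditioning on observations at any set of sites of $U$.

\section{Estimates on influences}\label{SECT INF}

The two lemmas of this section are the only places where the decay of influences is turned into estimates. For a finite subtree $W$, let $\tau_\nu(u,W)=\tau_\nu(u,w)$, where $w$ is the point of $W$ closest to $u$. If $f$ is a $[0,1]$-valued function of $x_W$, the Markov property shows that $\nu(f\mid x_u)$ has oscillation at most $\tau_\nu(u,W)$.

\begin{lem}\label{LEM OBS}
Let $x$ have law $\nu\in\cN(U,Z)$, let $o_u$ be observations at the sites of $U'\subseteq U$, and let $t$ be an independent label field. Let $\nu^\theta$ be the conditional law of $x$ given $t$ and those $o_u$ with $t_u<\theta$. If $W$ is a finite subtree and $f$ is a $[0,1]$-valued function of $x_W$, then
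$$\E\,|\nu^\theta(f)-\nu(f)|^2\le\frac{M}{1-\gamma}\,|W|\,\gamma^{d(U',W)}\,\theta .$$
\end{lem}

\begin{proof}
By martingale convergence we may assume that $U'$ is finite. Then $s\mapsto\nu^s(f)$ is a pure jump martingale, in which each unobserved site $u$ is observed at rate $1$. The mean square of the resulting jump is at most the $\nu^s$-variance of $\nu^s(f\mid x_u)$, hence at most $\tau_{\nu^s}(u,W)^2$. Since $\nu^s\in\cN(U,Z)$, we can sum over $u$ using \eqref{EQ KS}. Now integrate over $s\le\theta$.
\end{proof}

The second lemma says that covariances depend on the edge marginals in a Lipschitz manner.

\begin{lem}\label{LEM LIP}
Let $\nu,\nu'$ be Markov measures, and let $\Delta(E)$ be the distance between their marginals on an edge $E$. Let $v_0,\dots,v_n$ be a geodesic with $n\geq1$ and edges $E_i=\{v_i,v_{i+1}\}$. If $f$ and $g$ are $[0,1]$-valued functions of $x_{E_0}$ and $x_{v_n}$ respectively, then
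$$|\Cov_\nu(f,g)-\Cov_{\nu'}(f,g)|\le C\sum_{i=0}^{n-1}\tau_\nu(v_i,E_0)\,\Delta(E_i)\,\tau_{\nu'}(v_{i+1},v_n)$$
for an absolute constant $C$.
\end{lem}

\begin{proof}
Put $f_0=f$, and for $i\ge1$ put $f_i=\nu(f\mid x_{v_i})$ and $g_i=\nu'(g\mid x_{v_i})$. Define these functions on null values of $x_{v_i}$ without enlarging their ranges. Then $f_i$ has oscillation at most $\tau_\nu(v_i,E_0)$, and both $g_i$ and $g_{i+1}$ have oscillation at most $\tau_{\nu'}(v_{i+1},v_n)$.

For $i\ge1$ set $A_i=\Cov_\nu(f_i,g_i)$ and $A_i'=\Cov_{\nu'}(f_i,g_i)$, and set $A'_0=\Cov_{\nu'}(f,g)$. Note that $A_n=\Cov_\nu(f,g)$. The Markov property gives
$$A_{i+1}=\Cov_\nu(f_i,g_{i+1}),\qquad A_i'=\Cov_{\nu'}(f_i,g_{i+1})\qquad(0\le i<n).$$
Thus $A_{i+1}-A_i'$ and $A_i-A_i'$ are each the difference, under $\nu$ and $\nu'$, of the covariance of two fixed functions of $x_{E_i}$. Such a difference is at most a constant times $\Delta(E_i)$ times the two oscillations. Finally,
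\begin{equation*}
A_n-A_0'=\sum_{i=0}^{n-1}(A_{i+1}-A_i')-\sum_{i=1}^{n-1}(A_i-A_i').\qedhere
\end{equation*}
\end{proof}

\section{Schedules and passes}\label{SECT PASS}

In this section and the next two, we fix disjoint random sets $U_0$ and $U$, with $U$ being $L$-separated. We assume that they are functions of finitely many shared label fields. Put
$$\cB=\cS\vee\salg(\sigma|_{U_0}).$$
Our goal, reached in Proposition \ref{PROP CORE}, is to convert $\sigma|_U$ into an i.i.d.\ process independent of $\cB$.

\begin{defn}
A \emph{schedule} is a finite sequence of processes $w^1,\dots,w^N$, called \emph{steps}, with values in finite sets $Z_1,\dots,Z_N$. The \emph{past} of $w^j$ is $\cP_j=\cB\vee\salg(w^1,\dots,w^{j-1})$. We require that the conditional law of $(\sigma,w^j)$ given $\cP_j$ lie in $\cN(U,Z_j)$ almost surely.
\end{defn}

The single step equal to $\sigma$ on $U$ and to $*$ elsewhere is a schedule. Every object we construct will depend on only finitely many label fields. So at each point there are \emph{fresh} shared and private fields, independent of $\sigma$, of the fields already used, and of everything constructed so far.

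Let $z$ be a step with past $\cP$, and let $U'\subseteq U$ be $\cS$-measurable. We measure the failure of conditional independence on $U'$ by the \emph{defect}
$$\df(z,U')=\E\Big[\one_{e\in U'}\big\|\law(z_e\mid\cP,\,z|_{U'\setminus\{e\}})-\law(z_e\mid\cP)\big\|\Big].$$
Suppose that $U'=\{v\in U'':t_v<\theta\}$, where $t$ is a fresh shared field and $U''\subseteq U$ depends only on earlier ones. Lemma \ref{LEM OBS}, applied to the sites of $U''\setminus\{e\}$ with $W=\{e\}$, gives
\begin{equation}\label{EQ DEF}
\df(z,U')\le C\sqrt\theta\;\Prob(e\in U'),
\end{equation}
where $C$ depends only on $\mu$ and the size of the alphabet of $z$.

We now define our channel. Fix $0<\delta<1/2$. For probability vectors $p,q$ on $Z$, put $m(a)=(\min(p(a),q(a))-\delta)^+$ and $|m|=\sum_am(a)\le1-\delta$. With the convention $0/0=0$, define
$$\ell_{p,q}(a,b)=\one_{a=b}\,\frac{m(a)}{p(a)q(a)}+\frac{1}{1-|m|}\Big(1-\frac{m(a)}{p(a)}\Big)\Big(1-\frac{m(b)}{q(b)}\Big).$$
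This function is non-negative and bounded, and it is Lipschitz in $(p,q)$. The constants depend only on $\delta$ and $|Z|$, because $m(a)>0$ forces $p(a),q(a)>\delta$. Direct summation gives
\begin{equation}\label{EQ NORM}
\sum_bq(b)\,\ell_{p,q}(a,b)=1,\qquad\sum_ap(a)\,\ell_{p,q}(a,b)=1 .
\end{equation}
So $p(a)q(b)\ell_{p,q}(a,b)$ is a coupling of $p$ and $q$. Its mass off the diagonal is at most $1-|m|\le\|p-q\|+\delta|Z|$.

\begin{defn}
Let $z$ be a step with alphabet $Z$ and past $\cP$. A \emph{pass} for $z$ is specified by an $\cS$-measurable \emph{support} $U'\subseteq U$, a $\cP$-measurable process $q$ of probability vectors on $Z$ called the \emph{reference}, a number $\delta$, and an integer $k$ called the \emph{fineness}. Put $h=2^{-k}$ and $\Theta=\lceil\log(1/\delta)\rceil$, and take a fresh shared field $t$. Divide $U'$ into \emph{slots}
$$\{v\in U':(i-1)h\le t_v<ih\},\qquad1\le i\le\Theta/h,$$
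followed by a \emph{last slot} $\{v\in U':t_v\ge\Theta\}$.

We treat the slots in order. For $v$ in a slot other than the last, let $p_v$ be the conditional law of $z_v$ given $\cP$ and the outputs of the earlier slots. Using a fresh private field, draw the \emph{output} $y_v$ with
$$\Prob(y_v=b)=q_v(b)\,\ell_{p_v,q_v}(z_v,b),$$
independently at different sites. In the last slot, draw the $y_v$ independently with laws $q_v$. Set $y_v=*$ off $U'$. To \emph{insert} the pass is to place the restrictions of $y$ to the slots, each extended by $*$, into the schedule immediately before $z$.
\end{defn}

\begin{lem}\label{LEM PASS}
Inserting a pass produces a schedule. It does not change the conditional law of $(\sigma,w)$ given the past of $w$, for any step $w$ after $z$. Moreover:
\begin{enumerate}
\item[\rm(i)] for $v\in U'$, the conditional law of $y_v$ given the past of its slot is $q_v$;
\item[\rm(ii)] the probability that $e\in U'$ and $y_e\ne z_e$ is at most
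$$\df(z,U')+\E\big[\one_{e\in U'}\|\law(z_e\mid\cP)-q_e\|\big]+\delta(|Z|+1)\,\Prob(e\in U'),$$
where the defect is computed before the insertion;
\item[\rm(iii)] the defects of the new steps, each on its own slot, sum to at most $C\sqrt h$, where $C$ depends only on $\mu$ and $|Z|$;
\item[\rm(iv)] if $\cA$ is generated by $\cB$ and the old steps, then $\cA\vee\salg(y)=\cA\times B(c)$ with $c\le\sH(y_e\mid z_e,\cS)$.
\end{enumerate}
\end{lem}

\begin{proof}
The outputs are functions of $\cP$, $z$ and fresh private labels. Given $\cP$ and $z$, they are therefore independent of $\sigma$ and the later steps. This proves the second assertion. Given the earlier slots, the outputs of a slot are observations of $(\sigma,z)$. So the first assertion follows from the remark after Lemma \ref{LEM CLASS}.

Clause (i) is \eqref{EQ NORM}. The outputs preceding the slot of $e$ are functions of $\cP$, of $z|_{U'\setminus\{e\}}$, and of private labels. By Jensen's inequality, the mean distance from $p_e$ to $\law(z_e\mid\cP)$ is bounded by the defect. The last slot has relative density at most $\delta$, and (ii) follows.

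Condition on the history before some slot other than the last. The residual labels of the remaining sites again form a label field, and their channels are already determined. The argument for \eqref{EQ DEF} bounds the defect of this slot by $C\sqrt h$ times its density. The last slot has defect $0$, which gives (iii). For (iv), apply Lemma \ref{LEM REL} to the slots in order.
\end{proof}

\section{Locality of conditional laws}\label{SECT LOCAL}

By Lemma \ref{LEM PASS}(iii), the outputs of a pass become nearly independent as $k\to\infty$. The purpose of this section is to show that they do not at the same time become harder to decode.

Consider schedules depending on $k$, where $k$ ranges over an infinite set of integers. Let $\omega$ be a process whose law does not depend on $k$, and let $\by^k$ be a process with values in a fixed finite set. A \emph{local rule} is a measurable function of $\omega$ and finitely many coordinates of $\by$, not depending on $k$. A sequence of bounded random variables $F^k$ is \emph{local} if for every $\epsilon>0$ there is a local rule $\Phi$ with
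$$\limsup_k\E|F^k-\Phi(\omega,\by^k)|<\epsilon .$$
A sequence of random measures $\nu^k$ is \emph{local} if each $\nu^k$ is a function of $(\omega,\by^k)$ and $\nu^k(f)$ is local for every cylinder function $f$.

\begin{prop}\label{PROP LOCAL}
Let $z$ be a step whose past measures $\omega$ and $\by^k$. Suppose that the conditional law of $x=(\sigma,z)$ given this past is local. Insert a pass for $z$ of fineness $k$, with $\delta$ fixed, with support determined by $\omega$, and with reference given by a local rule. Let $t$ be its label field and $y^k$ its output. Then, along a subsequence, the conditional law of $x$ after the pass is local with respect to $(\omega,t)$ and $(\by^k,y^k)$.
\end{prop}

\begin{proof}
Constants in this proof may depend on $\mu$, $\delta$ and $|Z|$, but not on $k$. Off the support we put $q_v$ equal to the point mass at $*$ and take all likelihood functions to be $1$. Write $\xi=(\omega,\by)$.

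For dyadic $s\in[0,\Theta]$ and large $k$, let $\nu_s$ be the conditional law of $x$ after the slots with labels below $s$. The last slot carries no information, so $\nu_\Theta$ is the measure of interest. Let
$$\cE_s=\salg\big(\xi,\ \{(v,t_v,y_v):t_v<s\}\big),\qquad\cF_s=\cE_s\vee\salg(\nu_u:u\le s).$$
Let $\ell^s_v$ be the function $x\mapsto\ell_{p,q_v}(z_v,y_v)$, where $p$ is the $\nu_s$-law of $z_v$.

\emph{Step 1: increments.} Let $f$ be a $[0,1]$-valued function on an edge, and let $W$ be the $R$-neighborhood of that edge. We claim that for dyadic $s<s'=s+\theta$ and all large $k$,
\begin{equation}\label{EQ INC}
\E\Big|\nu_{s'}(f)-\nu_s(f)-\sum_{v\in W}\one_{s\le t_v<s'}\,\Cov_{\nu_s}(f,\ell^s_v)\Big|^2\le C\gamma^R\theta+C_R\,\theta^2 .
\end{equation}
Condition on the labels in $W$. Suppose first that none lies in $[s,s')$. Apply Lemma \ref{LEM OBS} in each slot and use the orthogonality of martingale increments. This gives the bound $C\gamma^R\theta$. The event that two or more labels lie in $[s,s')$ contributes at most $C_R\theta^2$.

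Suppose that exactly one label $t_v$ lies in $[s,s')$, and let $s_1$ be the start of its slot. By Lemma \ref{LEM OBS}, the marginals of $\nu_{s_1}$ and $\nu_s$ on $W$ differ by at most $C_R\theta$ in mean square. Reveal $y_v$ first within its slot. By \eqref{EQ NORM}, this changes $\nu_{s_1}(f)$ by exactly $\Cov_{\nu_{s_1}}(f,\ell_v^{s_1})$, which is a Lipschitz function of the marginal of $\nu_{s_1}$ on $W$. The remaining outputs before time $s'$ contribute at most $C_R\theta$ in mean square, again by Lemma \ref{LEM OBS}. This case has probability at most $|W|\theta$, so \eqref{EQ INC} holds.

\emph{Step 2: a limit.} The law of $(\omega,t)$ is fixed, and $(\by^k,y^k,(\nu_s)_s)$ ranges over a compact metrizable space. So along a subsequence the joint laws converge stably \cite{JM}. This means that expectations converge for all bounded functions which are measurable in $(\omega,t)$ and continuous in the other variables. We keep the same notation for the limit.

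The limit is $G$-invariant, each $\nu_s$ is Markov and satisfies \eqref{EQ KS}, and \eqref{EQ INC} holds. By the locality hypothesis, $\nu_0$ is a function of $\xi$. The following two properties also hold in the limit.
\begin{enumerate}
\item[(a)] For each cylinder function $f$, the process $\nu_s(f)$ is an $(\cF_s)$-martingale.
\item[(b)] Given $\cF_s$, the pairs $(t_v-s,y_v)$ with $t_v\ge s$ are independent, and each has law $\mathrm{Exp}(1)\times q_v$.
\end{enumerate}
Indeed, (a) holds before the limit. For a fixed finite set of sites, the probability that two of them share a slot other than the last is $O(h)$. Off that event their outputs are independent with laws $q_v$, by Lemma \ref{LEM PASS}(i). This gives (b).

\emph{Step 3: two copies.} Let $\nu'=(\nu'_s)$ be a copy of $\nu=(\nu_s)$ which is conditionally independent of it given $(\xi,t,y)$. Let $\cG_s=\cF_s\vee\salg(\nu'_u:u\le s)$. By (b), the conditional law of $(\nu'_u)_{u\le s}$ given $(\xi,t,y,\nu)$ is $\cE_s$-measurable. The same holds with the copies exchanged. Hence (a) and (b) hold for both copies with $\cG_s$ in place of $\cF_s$.

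Let $f$ range over the indicators of configurations on the $r$ edges $\{e,a_i\}$, and put
$$D(s)=\sum_f\E|\nu_s(f)-\nu'_s(f)|^2 .$$
Then $D(0)=0$, and $D(s')-D(s)$ is the mean square of the increment of the difference. Let $\ell'^{\,s}_v$ be defined from $\nu'_s$, and set
$$\Gamma_v(f)=\Cov_{\nu_s}(f,\ell_v^s)-\Cov_{\nu_s'}(f,\ell'^{\,s}_v).$$
Given $\cG_s$, the terms $\one_{s\le t_v<s'}\Gamma_v(f)$ are independent by (b) and have mean zero by \eqref{EQ NORM}. So \eqref{EQ INC} gives
\begin{equation}\label{EQ GRON}
D(s')-D(s)\le3\theta\sum_f\sum_{v\in G}\E\max_{y_v}\Gamma_v(f)^2+C\gamma^R\theta+C_R\theta^2 .
\end{equation}

Let $E$ be the edge of $f$, and let $v_0,\dots,v_n=v$ be the geodesic which begins with $E$. Use the notation of Lemma \ref{LEM LIP} for $\nu_s$ and $\nu_s'$. The functions $\ell_v^s$ and $\ell_v'^{\,s}$ differ by at most $C\Delta(E_{n-1})$. Together with that lemma, this gives
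$$|\Gamma_v(f)|\le C\sum_{i=0}^{n-1}\tau_{\nu_s}(v_i,E)\,\Delta(E_i)\,\tau_{\nu'_s}(v_{i+1},v).$$
Apply Cauchy--Schwarz, use $n\le(i+1)(n-i)$, and sum over $v$ using \eqref{EQ KS} for $\nu_s'$. We obtain
$$\sum_v\max_{y_v}\Gamma_v(f)^2\le C\sum_{E'}\big(1+d(E',E)\big)\,\tau_{\nu_s}(E',E)^2\,\Delta(E')^2 .$$
Here $E'$ ranges over all edges, and $\tau_{\nu_s}(E',E)$ is the influence between their closest points.

The edges $\{e,a_i\}$ represent the orbits of the free action of $G$ on edges. After summing over these $E$ and taking expectations, invariance allows us to sum instead over the $r$ representatives $E'$ and over all $E$. By \eqref{EQ KS} for $\nu_s$, the result is at most $CD(s)$. So \eqref{EQ GRON} becomes
$$D(s+\theta)\le(1+C\theta)D(s)+C\gamma^R\theta+C_R\theta^2 .$$
Iterate this inequality, let $\theta\to0$, and then let $R\to\infty$. We get $D(\Theta)=0$.

A Markov measure is determined by its edge marginals, so $\nu_\Theta=\nu'_\Theta$. Therefore $\nu_\Theta$ is a function of $(\xi,t,y)$ in the limit. For a cylinder function $f$, approximate $\nu_\Theta(f)$ in $L^1$ by a bounded function of $(\omega,t)$ and finitely many coordinates of $(\by,y)$. Stable convergence transfers this approximation to all large $k$ in the subsequence.
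\end{proof}

\section{Towers}\label{SECT TOWER}

We will enlarge a schedule infinitely many times. To control the limit, we keep track of certain nearly independent processes, together with the laws they are meant to have.

\begin{defn}
A \emph{tower} on a schedule consists of processes $y^1,\dots,y^m$, called \emph{carriers}, and of \emph{rules} $Q^1,\dots,Q^m$, as follows.

The carrier $y^i$ has a finite alphabet $Z^i$ and equals $*$ off an $\cS$-measurable set $U^i\subseteq U$. This set is partitioned into finitely many $\cS$-measurable pieces. The restriction of $y^i$ to each piece, extended by $*$, is a step of the schedule. Different pieces and different carriers use different steps.

For $v\in U^i$, the rule $Q^i_v$ is a probability vector on $Z^i$. It is an equivariant function of $\cB$ and of those coordinates $y^l_u$, with $l<i$ and $u\in vW_i$, whose step precedes the step of $y^i_v$. Here $W_i\subseteq G$ is a fixed non-empty finite set. Off $U^i$ we let $Q^i_v$ be the point mass at $*$.
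\end{defn}

Define the \emph{error} $\alpha_i$ of $y^i$ to be the sum of the defects of its steps, each on its own piece, plus
$$\E\big[\one_{e\in U^i}\|\law(y^i_e\mid\text{the past of its step})-Q^i_e(y)\|\big].$$
The tower is \emph{$\epsilon$-good} if there are $c_1,\dots,c_m\in(0,1/2)$ with
\begin{equation}\label{EQ GOOD}
c_i>\alpha_i+|W_i|\sum_{l<i}c_l,\qquad\sum_i\Big(c_i+\sH(c_i,1-c_i)+c_i\log|Z^i|\Big)<\epsilon .
\end{equation}

\begin{prop}\label{PROP ROUND}
Suppose that a schedule $w^1,\dots,w^N$ has an $\epsilon$-good tower $y^1,\dots,y^m$, and let $\epsilon'>0$. By inserting passes of a common, arbitrarily large fineness, we can obtain a schedule with an $\epsilon'$-good tower $\tilde y^1,\dots,\tilde y^{m'}$, where $m'\ge m$, such that:
\begin{enumerate}
\item[\rm(i)] for $i\le m$ the rule $Q^i$ is unchanged, and $\tilde y^i$ is made up of outputs of passes with reference $Q^i(\tilde y)$;
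\item[\rm(ii)] $\sum_{i\le m}\Prob(\tilde y^i_e\ne y^i_e)<\epsilon$;
\item[\rm(iii)] for each $j$ there is a function $\hat w^j_e$ of $\cS$ and $(\tilde y^i_e)_{i\le m'}$ with $\Prob(\hat w^j_e\ne w^j_e)<\epsilon'$;
\item[\rm(iv)] if $\cA$ and $\cA'$ are generated by $\cB$ and the old and new schedules respectively, then $\cA'=\cA\times B(c)$ with $c<\epsilon+\epsilon'$.
\end{enumerate}
\end{prop}

\begin{proof}
All passes have the same fineness $k$. We leave $k$ free until the end, and pass to a subsequence finitely many times.

\emph{Step 1: the old carriers.} Choose $\delta$ so small that the first inequality of \eqref{EQ GOOD} remains true after adding $\delta(|Z^i|+1)$ to its right side. Go through the steps of the carriers in the order of the schedule. For a step of $y^i$, insert a pass supported on its piece, and let $\tilde y^i$ be the output on that piece. Use the reference $Q^i(\tilde y)$, which involves only outputs already constructed.

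The vectors $Q^i_e(\tilde y)$ and $Q^i_e(y)$ agree unless some lower carrier has changed in $W_i$. So Lemma \ref{LEM PASS}(ii) and induction on $i$ give $\Prob(\tilde y^i_e\ne y^i_e)\le c_i$ for every $k$. This proves (i) and (ii). By Lemma \ref{LEM PASS}(i) and (iii), the error of $\tilde y^i$ tends to $0$ as $k\to\infty$.

\emph{Step 2: decoding an old step.} Fix $j$ and $\eta_j>0$, and put $z=w^j$. Let $\omega$ consist of $\sigma|_{U_0}$, the old steps before $z$, and the shared fields that have been used before the first pass for $z$. Let $\by^k$ consist of the outputs of Step 1 for the steps before $z$.

Before any pass is inserted for $z$, the conditional law of $(\sigma,z)$ is a function of $\omega$, by Lemma \ref{LEM PASS}. If Step 1 inserted a pass for $z$, add its label field to $\omega$ and its output to $\by^k$. In either case the conditional law of $(\sigma,z)$ is now local along a subsequence, by Proposition \ref{PROP LOCAL}.

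Choose $\theta>0$ small and then $n$ with $e^{-n\theta}<\eta_j/4$. For $l=1,\dots,n$ in turn, do the following. Take a fresh shared field and add it to $\omega$. Let $V_l$ be the set of sites of $U\setminus(V_1\cup\dots\cup V_{l-1})$ whose new label is below $\theta$. By locality, choose a local rule $q^{j,l}$ whose mean distance from the current conditional law of $z_e$ is less than $\eta_j/(4n)$ for large $k$. Insert a pass for $z$ with support $V_l$, with reference $q^{j,l}$, and with $\delta(|Z_j|+1)<\eta_j/4$. Call its output $y^{j,l}$. Add its label field to $\omega$ and its output to $\by^k$. Proposition \ref{PROP LOCAL} preserves locality along a further subsequence.

Let $\hat w^j$ equal $y^{j,l}$ on $V_l$, and $*$ elsewhere. By \eqref{EQ DEF}, the defects on the sets $V_l$ sum to at most $C\sqrt\theta$. We take $\theta$ so that this is less than $\eta_j/4$. Lemma \ref{LEM PASS}(ii) then gives $\Prob(\hat w^j_e\ne w^j_e)<\eta_j$ for large $k$.

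This construction does not use the Step 2 passes of any other old step, and by Lemma \ref{LEM PASS} it is unaffected by inserting them. We may therefore treat the indices $j$ in any order.

\emph{Step 3: the new rules.} The new tower consists of $\tilde y^1,\dots,\tilde y^m$, followed by the $y^{j,l}$ in lexicographic order. The reference $q^{j,l}$ is not yet a rule in the sense of towers, since it depends on $w^1,\dots,w^{j-1}$ through $\omega$.

The reference is a finite list of measurable functions of $\omega$, one for each value of finitely many coordinates of earlier carriers. The law of $\omega$ does not depend on $k$. So for any $\beta>0$ we can approximate $q^{j,l}$ in mean within $\beta$, uniformly in $k$, by a function which reads the old steps only in a finite window. In this function replace each $w^{j'}$ by $\hat w^{j'}$. The result is a rule $Q^{j,l}$ for the tower, with some window $W_{j,l}$. For large $k$, the error of $y^{j,l}$ is at most
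\begin{equation}\label{EQ ERR}
\beta+|W_{j,l}|\sum_{j'<j}\eta_{j'}+o(1).
\end{equation}

\emph{Step 4: the order of the choices.} We work backwards through the new tower, for $j=N,\dots,1$ and then for the carriers $\tilde y^m,\dots,\tilde y^1$.

On reaching $j$, choose $\eta_j$ and perform Step 2. Then, for $l=n,\dots,1$, choose the constant $c=c_{j,l}$ of \eqref{EQ GOOD} and perform Step 3 with $\beta=c/4$. From then on, require that the $\eta_{j'}$ with $j'<j$ and the constants of all lower carriers have total sum below $c/(4|W_{j,l}|)$. Treat the carriers $\tilde y^i$ in the same way, using their existing windows.

Each number is subject to finitely many conditions, all imposed before it is chosen, and all met by taking it small. By \eqref{EQ ERR}, the first inequality of \eqref{EQ GOOD} holds for large $k$. We can also arrange the second with $\epsilon'$ in place of $\epsilon$, as well as
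$$\eta_j<\min(\epsilon',1/2),\qquad\sum_j\big(\sH(\eta_j,1-\eta_j)+\eta_j\log|Z_j|\big)<\epsilon'.$$
Now fix a large $k$. Clause (iii) holds by Step 2. By Lemma \ref{LEM PASS}(iv), we have $\cA'=\cA\times B(c)$ with
$$c\le\sum_{i\le m}\sH(\tilde y^i_e\mid y^i_e)+\sum_j\sH(\hat w^j_e\mid w^j_e).$$
Fano's inequality gives (iv).
\end{proof}

\begin{prop}\label{PROP CORE}
For every $c>0$ there are an invariant $\sigma$-algebra $\cA$ and numbers $c'\le c$ and $t\le\infty$ such that
$$\cA=\big(\cB\vee\salg(\sigma|_U)\big)\times B(c')\qquad\text{and}\qquad\cA=\cB\times B(t).$$
\end{prop}

\begin{proof}
Start with the one-step schedule $\sigma|_U$ and the empty tower. Fix $\epsilon_n>0$ with $\sum_n\epsilon_n<c/2$. Apply Proposition \ref{PROP ROUND} repeatedly, with $(\epsilon,\epsilon')=(\epsilon_n,\epsilon_{n+1})$ and fineness at least $n$. Let $\cA$ be generated by $\cB$ and all steps ever constructed. Clause (iv) gives the first equality.

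By clause (ii) and the Borel--Cantelli lemma, each carrier converges almost surely to a process $\bar y^i$. By clauses (ii) and (iii), every step can be approximated arbitrarily well by functions of $\cS$ and the $\bar y^i$. Hence
$$\cA=\cB\vee\salg(\bar y^1,\bar y^2,\dots).$$

It remains to find the law of these limits. Let $F$ be a finite set of pairs $(i,v)$ which contains $(l,u)$ whenever it contains $(i,v)$, $l<i$ and $u\in vW_i$. Every finite set of pairs lies in such an $F$. Consider the carriers $\tilde y$ after round $n$, for $n$ large. Outside an $\cS$-measurable event of probability $O(|F|^22^{-n})$, no two coordinates in $F$ share a slot, other than the last slot of a pass. There, clause (i) and Lemma \ref{LEM PASS}(i) give, by conditioning in the order of the schedule,
$$\Prob\big(\tilde y|_F=b\ \big|\ \cB\big)=\prod_{(i,v)\in F}Q^i_v(b)(b^i_v).$$
The right side does not depend on $n$, so the same formula holds for $\bar y$. It says that the coordinates of $\bar y^i$ are conditionally independent given $\cB$ and $\bar y^1,\dots,\bar y^{i-1}$. Applying Lemma \ref{LEM REL} for $i=1,2,\dots$ gives the second equality.
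\end{proof}

\section{The isomorphism theorem}\label{SECT ISO}

Proposition \ref{PROP CORE} uses the shared labels and an additional amount $c$ of entropy. We now supply both from the chain. An isomorphism is \emph{over $\cS$} if it is the identity on $\cS$.

\begin{cor}\label{COR CORE}
Let $V$ be a random set depending on finitely many shared fields, and let $c>0$. Then for some $t\le\infty$ there is an isomorphism over $\cS$
$$\big(\cS\vee\salg(\sigma|_{G\setminus V})\big)\times B(c)\cong\cS\times B(t).$$
\end{cor}

\begin{proof}
A Borel graph of bounded degree has a finite Borel coloring \cite{KST}. Using one more shared field, we can thus split $G\setminus V$ into finitely many $L$-separated sets $U_1,\dots,U_m$. Put $\cB_0=\cS$ and $\cB_i=\cB_{i-1}\vee\salg(\sigma|_{U_i})$. Proposition \ref{PROP CORE} gives isomorphisms $\cB_i\times B(c/m)\cong\cB_{i-1}\times B(t_i)$ over $\cS$. Compose them.
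\end{proof}

We will use the following form of the Markov property. Let $J$ be a random set, determined by $\sigma$ and $\cS$, which contains no two neighbors. Suppose that $J$ does not change when $\sigma$ is altered arbitrarily on $J$. Then, given $\cS$, $J$ and $\sigma|_{G\setminus J}$, the spins on $J$ are independent, and each has its usual conditional law given its neighbors. Indeed, for finite $F$, the event $\{F\subseteq J\}$ and the value of $J$ on that event do not depend on $\sigma|_F$.

\begin{proof}[Proof of Theorem \ref{THM MAIN}]
Let $0$ be safe and let $1$ be another symbol. Let $V$ be the set of sites whose label in the first shared field is the smallest within distance $2$. This set is $3$-separated and has positive density.

Fix $n\ge3$. The \emph{pattern at $u$} prescribes the symbol $1$ at distance $n$ from $u$, and the symbol $0$ at distances $1,\dots,n-1$. It prescribes nothing at $u$. Let $I$ be the set of $u$ at which $\sigma$ matches the pattern. Let $I^*\supseteq I$ be the set of $u$ at which $\sigma$ matches it outside $V$.

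We claim that distinct $u,u'\in I^*$ satisfy $d(u,u')>n$, for any configuration $\sigma$. If $d(u,u')<n$, the two patterns conflict at all points beyond $u'$ at distance $n$ from $u$. If $d(u,u')=n$, they conflict at all points $v$ with $d(u,v)=2$ and $d(u',v)=n$. In each case there are two conflicting sites at distance $2$ from each other, and one of them is outside $V$. This proves the claim.

It follows that altering $\sigma$ on $I$ destroys no point of $I$ or of $I^*$. Applying this to the reverse alteration shows that it creates none either. Put
$$V'=\{v\in V:d(v,I^*)>n\}.$$
Altering $\sigma$ on $V'$ changes neither $I^*$ nor $I$. So $I$ and $V'$ are unchanged by alterations on $I\cup V'$, and this union contains no two neighbors. Define
$$\cX'=\salg(I,\ \sigma|_{G\setminus I}),\qquad\cD=\cS\vee\salg(I,\ V',\ \sigma|_{G\setminus(I\cup V')}).$$
Let $H_e$ be the entropy of the conditional law of $\sigma_e$ given the values at its neighbors, and put
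$$\eta=\E[\one_{e\in I}H_e],\qquad\eta'=\E[\one_{e\in V'}H_e].$$
Since $0$ is safe, $\eta>0$. The Markov property stated above and Lemma \ref{LEM REL} give, for some $\eta''$,
\begin{align}
\salg(\sigma)&=\cX'\times B(\eta),\label{EQ A}\\
\cX'\vee\cS&=\cD\times B(\eta'),\label{EQ B}\\
\cD\times B(\eta)&=\cS\vee\salg(V',\sigma|_{G\setminus V'})=\big(\cS\vee\salg(\sigma|_{G\setminus V})\big)\times B(\eta'').\label{EQ C}
\end{align}
For the last equality, note that $V'$ is determined by $\cS$ and $\sigma|_{G\setminus V}$.

Given the ball of radius $n-1$ about $e$, the spins at distance $n$ are independent. Each equals $0$ with probability bounded below, and at least half of them lie outside $V$. So $\Prob(e\in I^*)$ decays doubly exponentially in $n$. As $n\to\infty$, we therefore have $\eta\to0$ and $\eta'\to\Prob(e\in V)\,\E H_e>0$. Fix $n$ with $c=\eta'-\eta>0$. By \eqref{EQ B}, \eqref{EQ C} and Corollary \ref{COR CORE}, there are isomorphisms over $\cS$
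$$\cX'\times\cS\ \cong\ \cD\times B(\eta)\times B(c)\ \cong\ \cS\times B(t)$$
for some $t\le\infty$.

Bowen \cite{B11} proved that over a group containing a non-abelian free group, any two non-trivial Bernoulli shifts are factors of each other. In particular, $\cS$ is a factor of $B(\eta)$. An isomorphism over $\cS$ remains one when $\cS$ is replaced on both sides by an extension of $\cS$. Using \eqref{EQ A}, we conclude that
\begin{equation*}
(K^G,\mu)\cong\cX'\times B(\eta)\cong B(\eta)\times B(t).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR ENT}]
We have $\mu\cong B(t)$ for some $t$. The sofic entropy of $B(t)$ equals $t$ for every sofic approximation, and is at most the entropy of any generating partition \cite{B10b,KL}. So $t$ is finite and equals the Rokhlin entropy. The $f$-invariant of $B(t)$ is $t$ \cite{B10a}, and that of a Markov chain is given by the stated formula \cite{B10c}. Thus $t=f$. Generators with $\sH(\bar p)>f$ exist by \cite{S1}. The case $\sH(\bar p)=f$, and the classification, follow from the isomorphism of Bernoulli shifts of equal base entropy.
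\end{proof}

\section{The hard-core model}\label{SECT HC}

It remains to verify the uniform Kesten--Stigum condition for $\mu_\lambda$. The symbol $0$ is clearly safe. Put $b=2r-1$.

\begin{lem}\label{LEM POT}
Suppose that $A\ge0$ and $\lambda_0>0$ satisfy
\begin{equation}\label{EQ POT}
\Big(\frac{R}{1+R}\Big)^2\Big(A+\log\frac{\lambda_0}{R}\Big)\le\log(1+R)+\frac Ab\qquad\text{for all }R>0 .
\end{equation}
Then $\mu_\lambda$ satisfies the uniform Kesten--Stigum condition for every $\lambda<\lambda_0$.
\end{lem}

\begin{proof}
The restriction of $\mu_\lambda$ to a ball is the hard-core model on a finite tree, with fugacity $\lambda$ in the interior and a smaller fugacity at the leaves. A pin to $0$ sets a fugacity to $0$. A pin to $1$ has the same effect on influences as setting the fugacities of the site and its neighbors to $0$. So it suffices to consider finite trees of degree at most $b+1$, with fugacities $\lambda_v\le\lambda$ outside an $L$-separated set $U$ and arbitrary finite fugacities on $U$. We take $L\ge4$.

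Root the tree at $u$. Define recursively
$$R_v=\lambda_v\prod_{w\text{ a child of }v}(1+R_w)^{-1},\qquad\rho_v=\frac{R_v}{1+R_v}.$$
Then $\rho_v$ is the probability that $v$ is occupied given that its parent is not. Therefore $\tau(u,v)\le\Pi(v)$, where $\Pi(v)$ is the product of the $\rho_w$ along the geodesic from $u$ to $v$, omitting $u$.

Put $\kappa=\frac12\log(\lambda_0/\lambda)$, and for $v\neq u$ define
$$\chi_v=\log(1+\min(R_v,\lambda)),\qquad\phi_v=A+\kappa+\sum_{w\text{ a child of }v}\chi_w .$$
The numbers $\phi_v$ lie between $\kappa$ and $\bar\phi=A+\kappa+b\log(1+\lambda)$. If $v\notin U$ and $R_v>0$, then $R_v\le\lambda$ and $\phi_v+\kappa\le A+\log(\lambda_0/R_v)$. So \eqref{EQ POT} gives, for all $v\notin U$,
$$\rho_v^2\phi_v\le\gamma_0\,(\chi_v+A/b),\qquad\text{where }\gamma_0=\bar\phi/(\bar\phi+\kappa)<1 .$$
For $v\in U$ we have $\rho_v^2\le\min(1,\log(1+R_v))$. So the same inequality holds with an extra factor $C_0\ge1$, which does not depend on $L$. Put $c_v=C_0$ on $U$ and $c_v=1$ elsewhere. Summing over at most $b$ children, we obtain
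$$\sum_{w\text{ a child of }v}\frac{\rho_w^2}{c_w}\,\phi_w\le\gamma_0\,\phi_v\qquad(v\ne u).$$
A geodesic of length $n$ meets $U$ at most $1+n/L$ times. Iterating the last inequality therefore gives
$$\sum_{v:\,d(u,v)=n}\Pi(v)^2\le C\big(\gamma_0C_0^{1/L}\big)^n .$$
Fix $L$ so large that $\gamma=\gamma_0C_0^{1/L}<1$.

We must also bound the influences towards $u$. Let $u=v_0,\dots,v_n=v$ be a geodesic with $n\ge4$. One of the pairs $(v_{n-1},v_n)$ and $(v_{n-3},v_{n-2})$ avoids $U$; call it $(w',w)$. The occupation probabilities $p_{w'}$ and $p_w$ are at most $\lambda/(1+\lambda)$. If $p_w=0$ then $\tau(v,u)=0$. Otherwise we use $\rho_w=p_w/(1-p_{w'})$ to get
$$\tau(v,u)\le\tau(w,u)=\frac{|\Cov(\sigma_u,\sigma_w)|}{p_w(1-p_w)}=\frac{|\Cov(\sigma_u,\sigma_{w'})|}{(1-p_{w'})(1-p_w)}\le(1+\lambda)^2\,\Pi(w').$$
Each $w'$ arises from at most $b^3$ vertices $v$ at distance $n$. This proves \eqref{EQ KS}.
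\end{proof}

\begin{proof}[Proof of Theorem \ref{THM HC}]
Differentiation shows that $(1+R)^2\log(1+R)\ge R+\frac32R^2$. Hence
$$\frac{(1+R)^2}{R^2}\log(1+R)+\log R\ \ge\ \frac32+\frac1R+\log R\ \ge\ \frac52 .$$
This is \eqref{EQ POT} with $A=0$ and $\lambda_0=e^{5/2}$. Clause (ii) follows from Lemma \ref{LEM POT} and Theorem \ref{THM MAIN}.

Now let $r=2$, so that $b=3$. In terms of $s=1/R$ and $a=A/3$, inequality \eqref{EQ POT} says that $g(s)\ge A+\log\lambda_0$ for all $s>0$, where
$$g(s)=(1+s)^2\big(\log(1+1/s)+a\big)-\log s .$$
We compute
$$g'(s)=2(1+s)\big(\log(1+1/s)+a\big)-\frac{2+s}{s},\qquad g''(s)=2\big(\log(1+R)-R+R^2+a\big).$$
Choose
$$a=\frac12+\frac1{\sqrt3}-\log\frac{3+\sqrt3}{2}=0.21\ldots>0 .$$
Then $g$ is convex and $g'$ vanishes at $s_0=\sqrt3-1$. Put $R_0=1/s_0=(1+\sqrt3)/2$. The minimum of $g$ is
$$g(s_0)=A+\log\big(R_0(1+R_0)^3\big)=A+\log\lambda_{\rm KS}.$$
So $\mu_\lambda$ is Bernoulli for $\lambda<\lambda_{\rm KS}$.

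The converse is the standard spectral obstruction (compare \cite{L17}). If $\lambda>\lambda_{\rm KS}$ then $\theta>R_0/(1+R_0)=1/\sqrt3$. The correlation of $\sigma_e$ and $\sigma_v$ is $(-\theta)^{d(e,v)}$. For a factor of a Bernoulli shift, the representation on mean-zero functions is contained in a multiple of the regular representation. Haagerup's inequality \cite{Ha} says that in the regular representation, the sum of the elements of the sphere $S_n$ of radius $n$ has norm at most $(n+1)|S_n|^{1/2}$. If $\mu_\lambda$ were such a factor, we would therefore have $|S_n|\theta^n\le(n+1)|S_n|^{1/2}$ for all $n$. Since $|S_n|=4\cdot3^{n-1}$, this fails for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A18} T. Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. IH\'ES 128 (2018), 1--119.

\bibitem{B10a} L. Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010), 1387--1400.

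\bibitem{B10b} L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010), 217--245.

\bibitem{B10c} L. Bowen, \emph{Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula}, Ergodic Theory Dynam. Systems 30 (2010), 1629--1663.

\bibitem{B11} L. Bowen, \emph{Weak isomorphisms between Bernoulli shifts}, Israel J. Math. 183 (2011), 93--102.

\bibitem{B20} L. Bowen, \emph{Examples in the entropy theory of countable group actions}, Ergodic Theory Dynam. Systems 40 (2020), 2593--2680.

\bibitem{CYYZ} X. Chen, X. Yang, Y. Yin and X. Zhang, \emph{Spectral independence beyond total influence on trees and related graphs}, arXiv:2404.04668.

\bibitem{EHSV} C. Efthymiou, T. P. Hayes, D. \v Stefankovi\v c and E. Vigoda, \emph{Optimal mixing via tensorization for random independent sets on arbitrary trees}, arXiv:2307.07727.

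\bibitem{FO} N. A. Friedman and D. S. Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. 5 (1970), 365--394.

\bibitem{Ha} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{H63} M. Horstein, \emph{Sequential transmission using noiseless feedback}, IEEE Trans. Inform. Theory 9 (1963), 136--143.

\bibitem{JM} J. Jacod and J. M\'emin, \emph{Sur un type de convergence interm\'ediaire entre la convergence en loi et la convergence en probabilit\'e}, S\'eminaire de Probabilit\'es XV, Lecture Notes in Math. 850, Springer, 1981, 529--546.

\bibitem{KS} M. Keane and M. Smorodinsky, \emph{Bernoulli schemes of the same entropy are finitarily isomorphic}, Ann. of Math. 109 (1979), 397--406.

\bibitem{KST} A. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999), 1--44.

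\bibitem{KL} D. Kerr and H. Li, \emph{Bernoulli actions and infinite entropy}, Groups Geom. Dyn. 5 (2011), 663--672.

\bibitem{K84} J. C. Kieffer, \emph{A simple development of the Thouvenot relative isomorphism theory}, Ann. Probab. 12 (1984), 204--211.

\bibitem{L17} R. Lyons, \emph{Factors of IID on trees}, Combin. Probab. Comput. 26 (2017), 285--300.

\bibitem{NSZ} D. Nam, A. Sly and L. Zhang, \emph{Ising model on trees and factors of IID}, Comm. Math. Phys. 389 (2022), 1009--1046.

\bibitem{OAI} OpenAI, \emph{The sharp factor-of-IID threshold for the free Ising model on regular trees}, preprint, September 2026, github.com/openai/math.

\bibitem{O70a} D. Ornstein, \emph{Bernoulli shifts with the same entropy are isomorphic}, Adv. Math. 4 (1970), 337--352.

\bibitem{O70b} D. Ornstein, \emph{Two Bernoulli shifts with infinite entropy are isomorphic}, Adv. Math. 5 (1970), 339--348.

\bibitem{RV} M. Rahman and B. Vir\'ag, \emph{Local algorithms for independent sets are half-optimal}, Ann. Probab. 45 (2017), 1543--1577.

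\bibitem{S1} B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups I}, Invent. Math. 215 (2019), 265--310.

\bibitem{S2} B. Seward, \emph{Krieger's finite generator theorem for actions of countable groups II}, J. Mod. Dyn. 15 (2019), 1--39.

\bibitem{S3} B. Seward, \emph{Positive entropy actions of countable groups factor onto Bernoulli shifts}, J. Amer. Math. Soc. 33 (2020), 57--101.

\bibitem{S4} B. Seward, \emph{Bernoulli shifts with bases of equal entropy are isomorphic}, J. Mod. Dyn. 18 (2022), 345--362.

\bibitem{SF} O. Shayevitz and M. Feder, \emph{Optimal feedback communication via posterior matching}, IEEE Trans. Inform. Theory 57 (2011), 1186--1222.

\bibitem{St} A. M. Stepin, \emph{Bernoulli shifts on groups}, Dokl. Akad. Nauk SSSR 223 (1975), 300--302.

\bibitem{T75} J.-P. Thouvenot, \emph{Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli}, Israel J. Math. 21 (1975), 177--207.

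\bibitem{YW} T. Yamada and S. Watanabe, \emph{On the uniqueness of solutions of stochastic differential equations}, J. Math. Kyoto Univ. 11 (1971), 155--167.

\end{thebibliography}

\end{document}
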